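\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}

\title[Shear leakage and decay in thermoelasticity]{Shear leakage, planar rays, and polynomial decay in three-dimensional thermoelasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In linear thermoelasticity, heat conduction damps only the longitudinal part of the displacement. Lebeau and Zuazua proved that the energy has no uniform decay rate in a convex domain, and that smooth solutions decay polynomially in two dimensions. We answer the corresponding question in three dimensions. For a generic bounded smooth domain, convex or not, the energy is $O(1/t)$ for all data in the domain of the generator. The obstruction is a shear wave that travels in a plane and is polarized normal to it, since its principal amplitude never acquires a longitudinal part. We show that generically such waves are confined to periodic rays with at most three reflection points, and that they leak into the longitudinal polarization at the next order. The result fails without a condition on the domain: there are strictly convex domains with no undamped mode on which the decay is at best logarithmic.
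\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An isotropic elastic body carries pressure waves and shear waves. If the body conducts heat, pressure waves lose energy because they change the volume, while shear waves do not. A shear wave can therefore decay only by passing its energy to the other family. In this paper we estimate how quickly this happens in three dimensions.

Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary and outer unit normal $\nu$. The displacement $u$ and the temperature $\theta$ satisfy
\begin{equation}\label{eq:thermo}
\begin{cases}
\partial_t^2u-\Delta^*u+\beta\nabla\theta=0&\text{in }(0,\infty)\times\Omega,\\
\partial_t\theta-\kappa\Delta\theta+\beta\dv\partial_tu=0&\text{in }(0,\infty)\times\Omega,\\
u=0,\quad\theta=0&\text{on }(0,\infty)\times\partial\Omega,
\end{cases}
\end{equation}
where $\Delta^*=\mu\Delta+(\lambda+\mu)\nabla\dv$, and $\mu$, $\lambda+\mu$, $\beta$, $\kappa$ are positive constants. After rescaling $t$ and $\theta$ we may assume that the shear speed is $1$, so that
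\[
\Delta^*=\Delta+(c^2-1)\nabla\dv,\qquad c>1.
\]
The energy
\[
E(t)=\frac12\int_\Omega\Big(|\partial_tu|^2+|\nabla u|^2+(c^2-1)|\dv u|^2+|\theta|^2\Big)dx
\]
satisfies $E'=-\kappa\int_\Omega|\nabla\theta|^2dx$. The question is whether $E(t)$ decays like a power of $t$ when the initial data are smooth.

\subsection{Motivation}
Dafermos \cite{Daf68} proved that $E(t)\to0$ for all data exactly when the problem
\begin{equation}\label{eq:dafermos}
-\Delta u=k^2u,\quad \dv u=0\quad\text{in }\Omega,\qquad u|_{\partial\Omega}=0
\end{equation}
has no nonzero solution. This holds for generic domains and fails for solids of revolution. Exponential decay is known for radially symmetric solutions \cite{JMR98}, which contain no shear waves.

Lebeau and Zuazua \cite{LZ99} reduced uniform decay to the observability of the Lam\'e system from its longitudinal part. They proved that the decay is never uniform in a convex domain; see also Koch \cite{Koc00}. In two dimensions they showed that smooth solutions nevertheless decay polynomially to a finite-dimensional space, unless the domain is a disc or an annulus. They also observed that polarization creates an additional obstruction in three dimensions. Burq and Lebeau \cite{BL01} developed the propagation of polarized defect measures and applied it to uniform decay in three dimensions. Duyckaerts \cite{Duy04} obtained polynomial decay for the related system of magnetoelasticity, where the damping acts on a different part of the field.

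To our knowledge, polynomial decay for \eqref{eq:thermo} in three dimensions has remained open, and no rate for general smooth data was known in any convex domain of $\R^3$.

\subsection{Leakage detection and planar rays}
The new obstruction is easy to describe. Suppose a billiard ray stays in a plane with normal $e$. A shear wave along it, polarized along $e$, is reflected as a pure shear wave each time it meets the boundary. At the principal level it is never damped. Such rays cannot be removed by perturbing a convex domain. For example, the diameter is one, and every periodic ray with three reflections is planar.

Our approach has parallels with two ideas in the work of Yi \cite{Yi26} on inverse problems for multi-velocity systems, from which we take the notion of leakage. The first is \emph{off-polarization leakage}: a coupling that vanishes between the principal amplitudes of two wave families may be detected in the next term of the expansion. The second is \emph{self-adjoint cancellation}: after decoupling, the two families do not interact in the interior with respect to the natural pairing.

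The analogous effects take a different form here. The leakage coefficient computed in \cite{Yi26} is proportional to the gradient of the density, so it vanishes in a homogeneous body. Our leakage occurs at the reflections. Heuristically, a beam of wavelength $h$ occupies a region of size $h^{1/2}$ in phase space, and most rays in this region leave the plane at an angle of order $h^{1/2}$. We need a lower bound for all approximate solutions, not only for chosen beams, so we measure this leakage by a Poisson bracket and use the uncertainty principle.

An effect of size $h^{1/2}$ can be seen only if all other errors are $o(h^{1/2})$. Treating the pressure wave as a source term for the shear wave gives an error $o(1)$, which is too large. Cancellation in the interior reduces this error to a boundary term of the required size. No theorem of \cite{Yi26} is used in the proofs.

The reduction to $\dv u$ and the role of polarization go back to \cite{LZ99,BL01}. The commutator argument is the familiar one behind subelliptic estimates. The use of multijet transversality for billiards follows \cite{PS17}.

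\subsection{Overview and main results}
In Section \ref{sec:decoupling} we decouple the Lam\'e system and prove the cancellation estimate, Lemma \ref{lem:cancel}. In Section \ref{sec:leakage} we state an explicit geometric assumption \textbf{(H)} and prove the leakage estimate, Theorem \ref{thm:leakage}. In Section \ref{sec:generic} we show that \textbf{(H)} holds for generic domains, see Theorem \ref{thm:generic}. Section \ref{sec:thermo} contains the main result, Theorem \ref{thm:main}: for a generic smooth domain in $\R^3$, every solution of \eqref{eq:thermo} satisfies
\[
E(t)\le\frac Ct\Big(\|u(0)\|_{H^2}^2+\|\partial_tu(0)\|_{H^1}^2+\|\theta(0)\|_{H^2}^2\Big).
\]
Theorem \ref{thm:slow} shows that Dafermos' condition alone does not imply any polynomial rate. Remark \ref{rmk:limits} says what we leave open.

\section{Decoupling and cancellation for the Lam\'e system}\label{sec:decoupling}

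We write $\|\cdot\|$ for the norm of $L^2(\Omega)$ and $\|\cdot\|_\partial$ for that of $L^2(\partial\Omega)$. The semiclassical Sobolev norms on $\Omega$ and on $\partial\Omega$, in which each derivative carries a factor $h$, are denoted by $\|\cdot\|_m$ and $|\cdot|_s$. We consider sequences with $h\to0$ and omit the index. Unless another norm is named, $O(\cdot)$ and $o(\cdot)$ refer to $L^2(\Omega)$. For semiclassical analysis we refer to \cite{Zwo12}.

For integers $m\ge0$ we use the standard elliptic and trace estimates
\begin{align}
\|z\|_{m+2}&\le C\big(\|h^2\Delta^*z\|_m+\|z\|\big)\qquad\text{if }z|_{\partial\Omega}=0,\label{eq:ell1}\\
\|z\|_{m+2}&\le C\big(\|h^2\Delta z\|_m+\|z\|+h^{1/2}|z|_{m+3/2}\big),\label{eq:ell2}\\
h\|z\|_\partial^2&\le C\|z\|\,\|z\|_1,\qquad h^{1/2}|z|_{m+1/2}\le C\|z\|_{m+1}.\label{eq:trace}
\end{align}
For $w\in (H^2\cap H^1_0)(\Omega;\mathbb C^3)$ put
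\[
R=(1+h^2\Delta^*)w,\qquad D=h\dv w .
\]
Since $\dv\Delta^*=c^2\Delta\dv$, we have
\begin{equation}\label{eq:D}
(1+c^2h^2\Delta)D=h\dv R .
\end{equation}

\subsection{Regularity of the longitudinal part}
The function $D$ satisfies no boundary condition of its own. The first lemma shows that its derivatives are still controlled by its size.

\begin{lemma}\label{lem:reg}
Suppose $w=O(1)$ and $R=o(h^2)$. After changing $w$ by a term in $H^2\cap H_0^1$ which is $o(h^2)$ in $\|\cdot\|_2$, we have for every $m$
\begin{equation}\label{eq:reg}
\|w\|_m=O(1),\qquad \|R\|_m=o(h^2),\qquad \|D\|_m\le C_m\big(\|D\|+h^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $S=-h^2\Delta^*$ with Dirichlet conditions, and let $\chi\in C_c^\infty(\R)$ equal $1$ near $1$. Then $w-\chi(S)w=(1-\chi(S))(1-S)^{-1}R$, which is $o(h^2)$ in $\|\cdot\|_2$ by \eqref{eq:ell1}. Replace $w$ by $\chi(S)w$, so that $R$ is replaced by $\chi(S)R$. Iterating \eqref{eq:ell1} gives the first two statements.

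Next we remove high tangential frequencies. Identify a collar of the boundary with $[0,\delta)\times\partial\Omega$, and let $r$ be the first coordinate. For $j=0,1,2,3$ choose $\psi_j\in C_c^\infty([0,\delta))$ equal to $1$ near $0$, and $q_j\in C^\infty(\R)$ equal to $0$ on $(-\infty,K]$ and to $1$ near $+\infty$. We require $\psi_{j+1}=1$ near $\operatorname{supp}\psi_j$ and $q_{j+1}=1$ near $\operatorname{supp}q_j$. Put
\[
\mathbf q_j=q_j(-h^2\Delta_{\partial\Omega}),\qquad Q_j=\psi_j(r)\mathbf q_j,
\]
acting on each Cartesian component.

The field $z=Q_jw$ vanishes on $\partial\Omega$. If $K$ is large, its tangential derivatives give $\|h\nabla z\|^2\ge2\|z\|^2$. Hence
\[
-\big\langle(1+h^2\Delta^*)z,z\big\rangle\ge\|h\nabla z\|^2-\|z\|^2\ge\|z\|^2 .
\]
With \eqref{eq:ell1} this yields $\|z\|_{m+2}\le C\|(1+h^2\Delta^*)z\|_m$. Since $Q_j$ is a scalar tangential operator, $[h^2\Delta^*,Q_j]=hB_jQ_{j+1}+O(h^\infty)$, where $B_j$ is uniformly bounded from $\|\cdot\|_{m+2}$ to $\|\cdot\|_m$. Therefore
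\[
\|Q_jw\|_{m+2}\le C\|R\|_m+Ch\|Q_{j+1}w\|_{m+2}+O(h^\infty).
\]
Taking $j=1,2$ gives $\|Q_1w\|_m=O(h^2)$ for every $m$.

On the boundary $D=\nu\cdot h\partial_\nu w$, so $\mathbf q_0D=\mathbf q_0(\nu\cdot h\partial_\nu Q_1w)+O(h^\infty)$. By \eqref{eq:trace}, $h^{1/2}|\mathbf q_0D|_{m+3/2}=O(h^2)$. We also have $|(1-\mathbf q_0)D|_{m+3/2}\le C\|D\|_\partial$. Now \eqref{eq:ell2}, \eqref{eq:D} and \eqref{eq:trace} give
\[
\|D\|_{m+2}\le C\big(\|D\|_m+\|D\|^{1/2}\|D\|_1^{1/2}+h^2\big).
\]
Interpolation absorbs the intermediate norms into the left side.
\end{proof}

\subsection{Cancellation in the interior}
Let $P=-\frac12(h^2\Delta+1)$. We use the same letter for its Dirichlet realization, and put $U(t)=e^{-itP/h}$. These operators are scalar and act on each Cartesian component.

\begin{lemma}\label{lem:cancel}
Suppose $w$ satisfies \eqref{eq:reg} and $D=o(h)$. Then $Pw=o(h)$, and for every fixed $t\in\R$
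\begin{equation}\label{eq:cancel}
U(t)w=w+o(h^{1/2}).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:reg}, $\|D\|_m=o(h)$ for all $m$. Thus
\[
(1+h^2\Delta)w=R-(c^2-1)h\nabla D=o(h).
\]
Duhamel's formula alone would now give an error $o(1)$ in \eqref{eq:cancel}. To do better, consider the shear part
\[
w_S=w+c^2h\nabla D=w+o(h).
\]
By \eqref{eq:D} the pressure wave drops out of its equation:
\[
(1+h^2\Delta)w_S=R+h\nabla(1+c^2h^2\Delta)D=R+h^2\nabla\dv R=o(h^2).
\]
It remains only in the boundary value, and \eqref{eq:trace} gives
\[
\|w_S\|_\partial=c^2\|h\nabla D\|_\partial\le Ch^{-1/2}\|D\|_2=o(h^{1/2}).
\]

Let $\chi\in C_c^\infty(\R)$ be real and equal to $1$ near $0$. For $\|f\|=1$ put $z(s)=U(s)\chi(P)f$. Then $\|z(s)\|_2\le C$. Let $X$ be a smooth real vector field equal to $\partial_\nu$ on $\partial\Omega$. Green's formula gives
\[
\frac d{ds}\langle hXz,z\rangle=i\langle[P,X]z,z\rangle-\frac i2\|h\partial_\nu z\|_\partial^2 .
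\]
Both pairings are bounded, so $\int_{-|t|}^{|t|}\|h\partial_\nu z\|_\partial^2\,ds\le C_t$. A second application of Green's formula gives
\[
\Big|\frac d{ds}\langle w_S,z\rangle\Big|\le\frac1{2h}\|(1+h^2\Delta)w_S\|\,\|z\|+\frac12\|w_S\|_\partial\|h\partial_\nu z\|_\partial .
\]
Integrating between $0$ and $-t$, and taking the supremum over $f$, we find $(U(t)-1)\chi(P)w_S=o(h^{1/2})$. Finally, $w_S-w=o(h)$, and $(1-\chi(P))w=o(h)$ because $Pw=o(h)$.
\end{proof}

\section{Off-polarization leakage detection}\label{sec:leakage}

\subsection{Rays and the geometric assumption}
A \emph{ray} is a complete generalized billiard trajectory in $\overline\Omega$, in the sense of Melrose and Sj\"ostrand \cite{MS78}. Suppose no line has contact of infinite order with $\partial\Omega$. Then a ray is determined by any of its points in phase space. On a bounded time interval it consists of finitely many straight segments and gliding arcs, the latter being geodesics of $\partial\Omega$. Its direction is continuous except at transversal reflections. See \cite{MS78} and \cite[Section 24.3]{Hor85}. We write $\varphi_t$ for the resulting flow, so that $\varphi_t(x,\xi)=(x+t\xi,\xi)$ away from the boundary.

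A ray is \emph{planar} if it lies in a plane, and \emph{ordinary} if it meets $\partial\Omega$ only transversally. A \emph{chord} is a periodic ray that goes back and forth between two points.

Let $\rho_0=(x^0,\xi^0)$, with $x^0\in\Omega$ and $|\xi^0|=1$, be a point of an ordinary periodic ray. For $\rho\in T^*\Omega$ near $\rho_0$ and $j\in\mathbb Z$, let $\xi_j(\rho)\in\R^3$ be the momentum after $j$ reflections. Negative $j$ refers to the past, and $\xi_0(x,\xi)=\xi$. Each $\xi_j$ is smooth near $\rho_0$.

\begin{definition}\label{def:leak}
An ordinary planar periodic ray is \emph{leaking} in the following two cases.
\begin{enumerate}
\item It is not a chord, and at some point $\rho_0$ as above
\[
\mathcal B:=\big\{e\cdot(\xi_m-\xi_0),\,e\cdot(\xi_{2m}-\xi_0)\big\}(\rho_0)\ne0 .
\]
Here $m$ is the number of reflections in one period, $e$ is a unit normal of the plane, and $\{\cdot,\cdot\}$ is the Poisson bracket.
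\item It is a chord of length $L$, and the matrices $A_j=2(I-LK_j)$, $j=0,1$, satisfy
\[
A_0A_1\neq A_1A_0,\qquad \det A_0\cdot\det A_1\cdot\det(A_1A_0-4I)\ne0 .
\]
Here $K_0,K_1$ are the shape operators of $\partial\Omega$ at the two ends, with the sign that makes them positive for a ball. Both act on the plane orthogonal to the chord.
\end{enumerate}
\end{definition}

Both conditions involve only the reflection points and the second fundamental forms there. Our assumption \textbf{(H)} consists of three parts.
\begin{itemize}
\item \textbf{(H1)}: No line has contact of infinite order with $\partial\Omega$.
\item \textbf{(H2)}: For every plane $\Pi$, the set $Z(\Pi)$ of points $q\in\Pi\cap\partial\Omega$ with $\nu(q)$ parallel to $\Pi$ is finite.
\item \textbf{(H3)}: Every planar periodic ray is ordinary and leaking.
\end{itemize}

\begin{lemma}\label{lem:planar}
Assume \textbf{(H1)} and \textbf{(H2)}. Then every planar ray is periodic and has no gliding arc.
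\end{lemma}

\begin{proof}
Let the ray lie in $\Pi$. A gliding arc is not straight, by \textbf{(H1)}. Its acceleration is therefore nonzero on some subarc, and is parallel both to $\nu$ and to $\Pi$. This contradicts \textbf{(H2)}. So the ray is a broken line. At each reflection the jump of the direction is parallel both to $\nu$ and to $\Pi$, so all reflection points lie in the finite set $Z(\Pi)$. The ray thus uses finitely many directed segments. Each of them determines the whole ray, so the ray is periodic.
\end{proof}

We quote two facts about the scalar Dirichlet problem. Functions on $\Omega$ are extended by zero, and $\Op$ is the semiclassical Weyl quantization on $\R^3$.

\smallskip
\noindent\emph{Propagation of measures.} Assume \textbf{(H1)}. Let $z\in H^2\cap H^1_0$ satisfy $z=O(1)$ and $Pz=o(h)$. Then every semiclassical measure of $z$ is carried by $\overline\Omega\times S^2$, gives no mass to the transversal directions over $\partial\Omega$, and is invariant under $\varphi_t$. See \cite{GL93,Leb96,Bur97,BL01}. The versions stated for the wave equation apply, since $e^{it\sqrt{-\Delta}}z=e^{it/h}z+o(1)$ for the Dirichlet Laplacian.

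\smallskip
\noindent\emph{Egorov's theorem along a broken ray.} Suppose that $\rho_0$ and $\varphi_t(\rho_0)$ lie over $\Omega$, and that the ray between them meets $\partial\Omega$ only transversally. If $a\in C_c^\infty(T^*\Omega)$ is supported sufficiently near $\varphi_t(\rho_0)$, then
\begin{equation}\label{eq:egorov}
U(-t)\Op(a)U(t)=\Op(a\circ\varphi_t)+O_{L^2\to L^2}(h).
\end{equation}
This is a consequence of the reflected geometric optics parametrix. See \cite{GM79}, and \cite[Appendix A]{DZ13} for the semiclassical setting.

\subsection{The leakage estimate}

\begin{theorem}\label{thm:leakage}
Assume \textbf{(H)}. There are $C,h_0>0$ such that
\begin{equation}\label{eq:leakage}
\|w\|\le C\Big(\|\dv w\|+h^{-2}\|(1+h^2\Delta^*)w\|\Big)
\end{equation}
for all $0<h<h_0$ and $w\in(H^2\cap H_0^1)(\Omega;\mathbb C^3)$.
\end{theorem}

\begin{remark}
In particular, all but finitely many Dirichlet eigenfunctions of $\Delta^*$ satisfy $\|\dv w\|\ge C^{-1}\|w\|$. This is a quantitative form of the absence of solutions of \eqref{eq:dafermos}.
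\end{remark}

The rest of this section proves the theorem. If it fails, there is a sequence with $\|w\|\to1$, $R=o(h^2)$ and $D=o(h)$. By Lemma \ref{lem:reg} we may assume \eqref{eq:reg}, so Lemma \ref{lem:cancel} applies.

Pass to a subsequence with a matrix semiclassical measure $M\,d\mathsf n$:
\[
\langle\Op(a)w_i,w_j\rangle\longrightarrow\int aM_{ij}\,d\mathsf n,\qquad M\ge0,\quad\operatorname{tr}M=1 .
\]
The zero extension of $w$ has fixed compact support and is bounded in the semiclassical $H^1$ norm. Hence $\mathsf n$ has total mass $1$. We shall prove that $\mathsf n=0$.

\subsubsection{The principal level}

\begin{lemma}\label{lem:principal}
The measure $\mathsf n$ is invariant under $\varphi_t$ and is carried by planar rays.
\end{lemma}

\begin{proof}
Apply propagation of measures to $e\cdot w$ for constant $e\in\mathbb C^3$, and polarize. It follows that every $M_{ij}\,d\mathsf n$ is invariant. Hence $\mathsf n$ is invariant, and $M\circ\varphi_t=M$ almost everywhere for each $t$.

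Since $w\in H^1_0$, the divergence of its zero extension is the zero extension of $\dv w$. So $D\to0$ gives $\sum_i\xi_iM_{ij}=0$ almost everywhere, including over the boundary.

For almost every $\rho$ it follows that the direction of $\varphi_t(\rho)$ is orthogonal to the columns of $M(\rho)$ for all rational $t$. Let $e\ne0$ be the real or imaginary part of a column. The direction is continuous between reflections, so $e\cdot x$ is constant along the ray.
\end{proof}

\subsubsection{The next order}
By Lemma \ref{lem:planar} and \textbf{(H3)}, every planar ray is periodic, ordinary and leaking. Fix such a ray and a point $\rho_0$ on it over $\Omega$. If the ray is not a chord, take $\rho_0$ as in Definition \ref{def:leak}.

Let $\cI$ be the set of germs at $\rho_0$ of smooth $\R^3$-valued functions $b$ such that
\[
\Op(\chi b)\cdot w:=\sum_{i=1}^3\Op(\chi b_i)w_i=o(h^{1/2})
\]
for all smooth $\chi$ supported in some neighborhood of $\rho_0$. This set is closed under sums and under multiplication by smooth scalar germs. We say that a germ $e$ is \emph{absent} if $e^tMe=0$ almost everywhere near $\rho_0$. Every element of $\cI$ is absent. Since $M\ge0$ and $\operatorname{tr}M=1$, the measure $\mathsf n$ vanishes near $\rho_0$ as soon as three absent germs are linearly independent at $\rho_0$.

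\begin{lemma}\label{lem:constraints}
We have $\xi_j\in\cI$ for every $j\in\mathbb Z$.
\end{lemma}

\begin{proof}
Choose $t$ so that $\varphi_t(\rho_0)$ lies over $\Omega$ and is separated from $\rho_0$ by $j$ reflections. Put $a=\chi\circ\varphi_{-t}$. Then $\Op(a\xi)\cdot w=-i\Op(a)D+O(h)=O(h)$. By \eqref{eq:cancel},
\[
U(-t)\Op(a\xi)\cdot U(t)w=o(h^{1/2}).
\]
By \eqref{eq:egorov}, the left side equals $\Op(\chi\xi_j)\cdot w+O(h)$.
\end{proof}

\begin{lemma}\label{lem:bracket}
Let $a,b$ be real scalar germs with $\{a,b\}(\rho_0)\neq0$. If $ae\in\cI$ and $be\in\cI$, then $e$ is absent.
\end{lemma}

\begin{proof}
Take real cutoffs $\chi,\chi_1$ with small supports, such that $\chi=1$ near $\rho_0$ and $\chi_1=1$ near $\operatorname{supp}\chi$. Put $W=\Op(\chi e)\cdot w$. The operators $A=\Op(\chi_1a)$ and $B=\Op(\chi_1b)$ are self-adjoint, and $AW$ and $BW$ are $o(h^{1/2})$. Hence
\[
\Big|\frac ih\langle[A,B]W,W\rangle\Big|\le\frac2h\|AW\|\,\|BW\|\longrightarrow0 .
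\]
The left side converges to $\big|\int\{a,b\}\chi^2\,e^tMe\,d\mathsf n\big|$. On $\operatorname{supp}\chi$ the bracket does not vanish and has constant sign.
\end{proof}

\subsubsection{Rays that are not chords}
Choose $l$ so that $\xi_0$ and $\xi_l$ are linearly independent at $\rho_0$, and put
\[
N=\frac{\xi_0\times\xi_l}{|\xi_0\times\xi_l|},\qquad \alpha_j=N\cdot(\xi_{jm}-\xi_0),\quad j=1,2 .
\]
The germ $\xi_{jm}-\alpha_jN$ is a smooth combination of $\xi_0$ and $\xi_l$. So $\alpha_jN\in\cI$ by Lemma \ref{lem:constraints}.

At $\rho_0$ we have $N=\pm e$ and $\xi_{jm}-\xi_0=0$. Hence $d\alpha_j=\pm d\big(e\cdot(\xi_{jm}-\xi_0)\big)$ there, and $\{\alpha_1,\alpha_2\}(\rho_0)=\mathcal B\ne0$. By Lemma \ref{lem:bracket}, $N$ is absent. So are $\xi_0$ and $\xi_l$, and therefore $\mathsf n$ vanishes near $\rho_0$.

\subsubsection{Chords}
Here two polarizations are invisible at the principal level. Let the chord lie on the $x_3$-axis, let $e_1,e_2,e_3$ be the coordinate vectors, and let a prime denote the first two components. Put $z=(x',\xi')\in\R^4$. Let $y_j(\rho)\in\R^2$ be the first two coordinates of the reflection point between the segments with momenta $\xi_{j-1}$ and $\xi_j$.

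On $\{z=0\}$ we have $y_j=0$ and $\xi_j=(-1)^j\xi_0$. The differentials $Y_j=dy_j(\rho_0)$ are thus linear maps $\R^4\to\R^2$, and $(Y_0,Y_1)$ are linear coordinates on $\R^4$. Linearizing the straight segments and the law of reflection gives
\[
d\xi_j'=(Y_{j+1}-Y_j)/L,\qquad d\xi_j'-d\xi_{j-1}'=-2K_jY_j,
\]
where $K_{j+2}=K_j$. Hence
\begin{equation}\label{eq:rec}
Y_{j+1}+Y_{j-1}=A_jY_j,\qquad A_{j+2}=A_j .
\end{equation}

Define
\[
b_j=\xi_j+\xi_{j-1}-s_j\xi_0\in\cI,
\]
where the scalar $s_j$ is chosen so that the third component of $b_j$ is zero. Then $b_j=0$ on $\{z=0\}$. Since $s_j$ and $\xi_0'$ both vanish at $\rho_0$,
\[
db_j'(\rho_0)=(Y_{j+1}-Y_{j-1})/L .
\]

We claim that the span $\mathcal Y$ of these differentials is the whole eight-dimensional space $\operatorname{Hom}(\R^4,\R^2)$. Let $F$ be the linear return map, so that $Y_{j+2}=Y_jF$. The space $\mathcal Y$ is spanned by the maps $Y_j(F-I)$, and it is stable under composition with $F$.

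A fixed vector of $F$ is a two-periodic solution of \eqref{eq:rec}. There is no nonzero one, because $\det(A_1A_0-4I)\neq0$. So $(F-I)^{-1}$ exists and is a polynomial in $F$. Therefore $Y_j\in\mathcal Y$ for all $j$. Using \eqref{eq:rec} repeatedly, we find in turn that
\[
A_jY_j,\qquad A_{j+1}A_jY_j,\qquad A_jA_{j+1}A_jY_j
\]
belong to $\mathcal Y$ for all $j$.

The symmetric matrices $A_j$ and $A_{j+1}$ do not commute. In an orthonormal eigenbasis of $A_j$, the matrix $A_j$ has distinct nonzero eigenvalues and $A_{j+1}$ has nonzero off-diagonal entries. Thus $I$ and $A_j$ span the diagonal matrices, and both off-diagonal entries of $A_{j+1}A_j$ are nonzero. It follows that $I$, $A_j$, $A_{j+1}A_j$, $A_jA_{j+1}A_j$ span all $2\times2$ matrices. Taking $j=0,1$ proves the claim.

Choose eight indices $j$ for which the differentials form a basis. By Taylor's formula,
\[
b_j=\sum_{a=1}^4\sum_{i=1}^2G_j^{ai}(\rho)\,z_ae_i
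\]
with smooth coefficients. The $8\times8$ matrix $G$ is invertible at $\rho_0$, so $z_ae_i\in\cI$ for all $a$ and $i=1,2$. Apply Lemma \ref{lem:bracket} to the first components of $x'$ and $\xi'$, whose bracket is $\pm1$. We conclude that $e_1$ and $e_2$ are absent. So is $\xi_0$, and again $\mathsf n$ vanishes near $\rho_0$.

\begin{proof}[End of the proof of Theorem \ref{thm:leakage}]
Every planar ray contains a point outside the support of $\mathsf n$. The support is invariant, so it meets no planar ray. Lemma \ref{lem:principal} then gives $\mathsf n=0$, a contradiction.
\end{proof}

\section{Generic domains}\label{sec:generic}

Fix a bounded smooth domain $\Omega_0\subset\R^3$. The restrictions to $\partial\Omega_0$ of diffeomorphisms of $\R^3$ form an open subset of $C^\infty(\partial\Omega_0;\R^3)$, hence a Baire space. Each of them determines a domain $\Omega$. A property is \emph{generic} if it holds on a residual subset of this space, for every $\Omega_0$. Convex domains with positive curvature form an open subset, so a generic property is also generic among them.

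\begin{theorem}\label{thm:generic}
A generic domain satisfies \textbf{(H)}, and \eqref{eq:dafermos} has no nonzero solution in it.
\end{theorem}

\begin{proof}
A $5$-jet of a surface consists of a point of $\R^3$, a tangent plane, and the Taylor coefficients of degrees $2$ to $5$ of the function whose graph over that plane is the surface. Let $J_s$ be the manifold of $s$-tuples of such jets at distinct points. The natural map from multijets of embeddings to $J_s$ is a submersion, and a semialgebraic set is a finite union of submanifolds. The multijet transversality theorem \cite[Chapter II, Theorem 4.13]{GG73} therefore gives the following statement. If a semialgebraic subset of $J_s$ has codimension greater than $2s$, then no $s$-tuple of jets of a generic boundary belongs to it. We apply this to countably many sets.

\emph{Step 1: \textbf{(H1)} and \textbf{(H2)}.} Given a jet and a unit tangent vector, choose Euclidean coordinates in which the surface is $x_3=f(x_1,x_2)$, with $f(0)=0$, $df(0)=0$, and the vector is $e_1$. Each of the systems
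\[
\partial_1^jf(0)=0\quad(2\le j\le5),\qquad\qquad\partial_1^j\partial_2f(0)=0\quad(1\le j\le4)
\]
consists of four independent conditions. The tangent vector supplies one parameter, so each system defines a subset of $J_1$ of codimension at least $3$. A generic boundary avoids both.

Avoiding the first set gives \textbf{(H1)}. If $q\in Z(\Pi)$, choose the coordinates at $q$ so that $\Pi=\{x_2=0\}$. The nearby points of $Z(\Pi)$ correspond to the zeros of $x_1\mapsto\partial_2f(x_1,0)$. This function vanishes to finite order at $0$, so $q$ is isolated. Since $Z(\Pi)$ is compact, \textbf{(H2)} follows.

\emph{Step 2: at most three reflection points.} By Lemma \ref{lem:planar}, a planar ray is now a periodic broken line. Let $q_1,\dots,q_s$ be its distinct reflection points. If they are collinear, every reflection is at normal incidence and the ray is a chord.

Suppose they are not collinear. The law of reflection shows that $\nu(q_i)$ is parallel to the nonzero vector
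\[
\frac{q_a-q_i}{|q_a-q_i|}+\frac{q_b-q_i}{|q_b-q_i|}
\]
for some indices $a,b\neq i$, possibly equal. For each of the finitely many choices of indices, prescribing the $s$ tangent planes has codimension $2s$. Coplanarity of the points adds $s-3$. Thus generically $s\le3$.

Let $s=3$. At each point the ray either always passes from one of the other two points to the other, or always returns to the same point at normal incidence. So the ray is the triangle $q_1q_2q_3$ or, after relabeling, the path $q_1q_2q_3q_2$. In both cases some point is visited once per period.

\emph{Step 3: no tangency.} Chords and the two types of rays just found are each described by a set of codimension $2s$ in $J_s$. A tangency involves one more boundary point, distinct from the $q_i$. It lies on a given segment, which is two conditions, and its tangent plane contains that segment, which is one more. The codimension in $J_{s+1}$ is $2s+3$. So generically all planar rays are ordinary.

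\emph{Step 4: leaking.} It suffices to show that, for each fixed position of the reflection points, the second fundamental forms which violate Definition \ref{def:leak} lie in a proper algebraic subset. The corresponding semialgebraic subset of $J_s$ then has codimension at least $2s+1$. For chords this is clear.

For $s=3$, take $\rho_0$ at the midpoint of a fixed segment. Then $\mathcal B$ is a polynomial in the three second fundamental forms, with semialgebraic dependence on the points. We show that this polynomial is not zero. Let the form be a nonzero multiple of $e\otimes e$ at a point visited once per period, and zero at the other two points. The linearized flow then commutes with reflection in the plane of the ray. So the variations of $x\cdot e$ and $\zeta=\xi\cdot e$ decouple from the others, and their return map is
\[
F=\begin{pmatrix}1&\ell'\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-\sigma&1\end{pmatrix}\begin{pmatrix}1&\ell''\\0&1\end{pmatrix},
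\]
where $\sigma\neq0$ and $\ell=\ell'+\ell''$ is the length of the ray. We have $\det(F-I)=2-\operatorname{tr}F=\sigma\ell$ and $|\{\zeta,\zeta F\}|=|\sigma|$. Since $F^2-I=F(F-I)+(F-I)$,
\[
|\mathcal B|=\big|\{\zeta(F-I),\zeta F(F-I)\}\big|=|\det(F-I)|\,\big|\{\zeta,\zeta F\}\big|=\sigma^2\ell\neq0 .
\]
This proves that \textbf{(H3)} is generic.

\emph{Step 5: Dafermos' condition.} This step is classical. The scalar Dirichlet spectrum is generically simple \cite{Mic72,Uhl76}. We recall the argument, because it also works for deformations supported in a given open set $\Gamma\subset\partial\Omega$.

Let $\phi_1,\phi_2$ be real orthonormal eigenfunctions with the same eigenvalue. Suppose no normal deformation supported in $\Gamma$ splits this eigenvalue to first order. Hadamard's formula then gives $(\partial_\nu\phi_1)^2=(\partial_\nu\phi_2)^2$ and $\partial_\nu\phi_1\,\partial_\nu\phi_2=0$ on $\Gamma$. So $\partial_\nu\phi_1=0$ on $\Gamma$, which contradicts unique continuation. Simplicity of any finite number of lowest eigenvalues is thus an open and dense property.

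If the spectrum is simple, a solution of \eqref{eq:dafermos} has the form $u=\phi\,e$, with $\phi$ a real eigenfunction and $e\in\mathbb C^3$ constant. Then $e\cdot\nabla\phi=0$, and the boundary condition forces $e=0$.
\end{proof}

\section{Application to thermoelasticity}\label{sec:thermo}

Let $\cH=H_0^1(\Omega)^3\times L^2(\Omega)^3\times L^2(\Omega)$, normed so that $\|(u,\partial_tu,\theta)\|_\cH^2=2E$. The system \eqref{eq:thermo} is generated by
\[
\cA(u,v,\theta)=\big(v,\ \Delta^*u-\beta\nabla\theta,\ \kappa\Delta\theta-\beta\dv v\big),
\]
with domain $\mathcal D(\cA)=(H^2\cap H_0^1)^3\times(H_0^1)^3\times(H^2\cap H_0^1)$. It is standard that $\cA$ has compact resolvent and generates a contraction semigroup, and that
\begin{equation}\label{eq:diss}
\operatorname{Re}\langle\cA V,V\rangle_\cH=-\kappa\|\nabla\theta\|^2,\qquad V=(u,v,\theta).
\end{equation}
Let $\cH_0$ be the closed span of the eigenvectors with imaginary eigenvalues. By \eqref{eq:diss}, these are the vectors $(u,iku,0)$ with $u$ a nonzero solution of \eqref{eq:dafermos}.

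\begin{theorem}\label{thm:main}
Assume \textbf{(H)}. Then $\cH_0$ is finite-dimensional, and there is $C>0$ such that
\begin{equation}\label{eq:decay}
E(t)\le\frac Ct\,\|V_0\|^2_{\mathcal D(\cA)},\qquad t>0,
\end{equation}
for all initial data $V_0\in\mathcal D(\cA)\cap\cH_0^\perp$. For a generic bounded smooth domain in $\R^3$, \eqref{eq:decay} holds for all $V_0\in\mathcal D(\cA)$ and all values of the material constants, with $C$ depending on them.
\end{theorem}

\begin{remark}\label{rmk:limits}
We do not claim that the exponent in \eqref{eq:decay} is optimal. A domain with a plane of symmetry violates \textbf{(H2)}, so ellipsoids are not covered. Treating them by this method would require a leakage estimate along gliding rays.
\end{remark}

\begin{proof}
We first show that
\begin{equation}\label{eq:resolvent}
\|V\|_\cH\le Ck^2\|(ik-\cA)V\|_\cH,\qquad V\in\mathcal D(\cA),
\end{equation}
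for all large $k>0$. Negative $k$ follows by complex conjugation.

If \eqref{eq:resolvent} fails, there is a sequence with $h=1/k\to0$, $\|V\|_\cH=1$, and
\[
(f,g,r):=(ik-\cA)V=o(h^2)\quad\text{in }\cH .
\]
By \eqref{eq:diss} and Poincar\'e's inequality, $\|\theta\|_{H^1}=o(h)$. Put $w=ku$. The first equation gives $v=iw-f$, so $w=O(1)$. The other two become
\begin{align}
R=(1+h^2\Delta^*)w&=-if-hg+\beta h\nabla\theta=o(h^2),\label{eq:Rth}\\
i\beta D-\kappa h\Delta\theta&=hr+\beta h\dv f-i\theta=o(h).\label{eq:Dth}
\end{align}
Pairing \eqref{eq:Rth} with $w$ shows that the elastic part of $\|V\|_\cH^2$ equals $\|w\|^2+o(1)$. Hence $\|w\|^2\to1/2$. Modify $w$ as in Lemma \ref{lem:reg}. This preserves the limit, the bound $R=o(h^2)$, and the bound in \eqref{eq:Dth}.

We claim that $D=o(h)$. Put $d=\|D\|+h$. By \eqref{eq:reg} and \eqref{eq:trace},
\[
\|h\nabla D\|\le Cd,\qquad\|D\|_\partial\le Ch^{-1/2}d .
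\]
By \eqref{eq:Dth}, $\|\theta\|_{H^2}\le C\|\Delta\theta\|\le Cd/h$. Therefore
\[
\|\partial_\nu\theta\|_\partial^2\le C\|\nabla\theta\|\,\|\theta\|_{H^2}=o(1)\,d .
\]
Pair \eqref{eq:Dth} with $D$ and integrate by parts. Since $h\le d$, we get
\begin{align*}
\beta\|D\|^2&\le o(h)\|D\|+\kappa\|\nabla\theta\|\,\|h\nabla D\|+\kappa h\|\partial_\nu\theta\|_\partial\|D\|_\partial\\
&\le o(h)\,d+o(h^{1/2})\,d^{3/2}=o(1)\,d^2 .
\end{align*}
Thus $\|D\|\le o(1)(\|D\|+h)$, which proves the claim. Now $\dv w=o(1)$ and $R=o(h^2)$, so Theorem \ref{thm:leakage} gives $\|w\|\to0$. This contradiction proves \eqref{eq:resolvent}.

Since $\cA$ has compact resolvent, \eqref{eq:resolvent} implies that $\cH_0$ is finite-dimensional. For a contraction semigroup, an eigenvector with imaginary eigenvalue is also an eigenvector of the adjoint. So $\cH_0^\perp$ is invariant. The part $\cA_1$ of $\cA$ in $\cH_0^\perp$ has no imaginary spectrum, and $\|(ik-\cA_1)^{-1}\|=O(k^2)$ as $|k|\to\infty$.

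We now use the theorem of Borichev and Tomilov \cite[Theorem 2.4]{BT10}. For a bounded semigroup on a Hilbert space whose generator $\cA_1$ has no imaginary spectrum, it states that the bound $\|(ik-\cA_1)^{-1}\|=O(|k|^\alpha)$ is equivalent to $\|e^{t\cA_1}\cA_1^{-1}\|=O(t^{-1/\alpha})$. Taking $\alpha=2$ gives \eqref{eq:decay}. The last statement follows from Theorem \ref{thm:generic}, whose conditions do not involve the material constants.
\end{proof}

\subsection{Absence of leakage along a spherical belt}
We finish by showing that Dafermos' condition cannot replace \textbf{(H)}. The example uses the classical toroidal modes of a ball.

\begin{theorem}\label{thm:slow}
There is a smooth strictly convex domain in $\R^3$ for which $\cH_0=\{0\}$ and
\[
\limsup_{t\to\infty}\ (\log t)\,\|e^{t\cA}\|_{\mathcal D(\cA)\to\cH}>0 .
\]
\end{theorem}

\begin{proof}
Let $B$ be the unit ball. By Step 5 in the proof of Theorem \ref{thm:generic}, a small deformation of $\partial B$ near a pole gives a strictly convex domain $\Omega$ with $\cH_0=\{0\}$. It coincides with $B$ near the equator.

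Let $k_\ell$ be the first positive zero of the spherical Bessel function $j_\ell$, so that $k_\ell/\ell\to1$. Let $\psi_\ell$ be the multiple of $j_\ell(k_\ell|x|)|x|^{-\ell}(x_1+ix_2)^\ell$ with norm $1$ in $L^2(B)$. The field $u_\ell=x\times\nabla\psi_\ell$ solves \eqref{eq:dafermos} in $B$, and its squared norm is $\ell(\ell+1)$.

Put $\varrho=(x_1^2+x_2^2)^{1/2}$ and fix $\varrho_0<1$. Let $\Phi=\exp(\epsilon\ell\max(\varrho_0-\varrho,0))$. Keeping only the angular derivative in Agmon's identity gives
\[
\int_B\Big(\frac{\ell^2}{\varrho^2}-k_\ell^2\Big)|\Phi\psi_\ell|^2\le\int_B\Big(|\nabla(\Phi\psi_\ell)|^2-k_\ell^2|\Phi\psi_\ell|^2\Big)=\epsilon^2\ell^2\int_{B\cap\{\varrho<\varrho_0\}}|\Phi\psi_\ell|^2 .
\]
For small $\epsilon$ and large $\ell$ this bounds $\Phi\psi_\ell$ in $L^2(B)$. By elliptic regularity, $\psi_\ell$ and each of its derivatives are exponentially small in $\overline B$ outside any neighborhood of the equator.

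Let $\chi$ be a cutoff equal to $1$ near the equator and supported where $\Omega$ coincides with $B$. Normalize $(\chi u_\ell,ik_\ell\chi u_\ell,0)$ to a unit vector $V_\ell\in\cH$. For some $\delta>0$,
\[
\|(ik_\ell-\cA)V_\ell\|_\cH\le Ce^{-2\delta\ell},\qquad\|V_\ell\|_{\mathcal D(\cA)}\le C\ell .
\]
Duhamel's formula gives $\|e^{t\cA}V_\ell\|_\cH\ge1/2$ at $t=e^{\delta\ell}$ for large $\ell$. At these times $\|e^{t\cA}\|_{\mathcal D(\cA)\to\cH}\ge\delta/(2C\log t)$.
\end{proof}

\end{document}
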